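# Complete intersection models of varieties and the smoothing of cycles in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every integral separated scheme of finite type over a field or a Dedekind domain admits a projective birational morphism from a local complete intersection. We use this in place of resolution of singularities to study a smooth quasi-projective variety over an arbitrary field. Its integral Chow groups are generated by subvarieties with smooth normalization, and below the middle dimension by smooth subvarieties in general position. We also answer two questions of Benoist. Chow groups of smooth projective varieties over an infinite field are generated by normal Cohen–Macaulay subvarieties, and 3-cycles on sixfolds are smoothable.

## 1. Introduction

A *variety* is an integral separated scheme of finite type over a field. A Noetherian scheme is *lci* if its local rings are complete intersections. Recall that

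regular ⟹ lci ⟹ Gorenstein ⟹ Cohen–Macaulay.

### Previous results

**Cycles.** Borel and Haefliger [BH] asked whether cycles on a smooth projective variety $X$ of dimension $n$ are combinations of smooth subvarieties. A class in $\mathrm{CH}_d(X)$ with this property is called *smoothable*. In characteristic 0, Hironaka [Hi] proved smoothability for $d\le 3$ and $2d<n$. Kleiman [Kl] treated $(d,n)=(2,4)$ and $(3,5)$. Kollár and Voisin [KV] treated all $d$ with $2d<n$, and Huang [Hu] extended their theorem to algebraic cobordism. Smoothability fails for $(d,n)=(4,6)$ [BD] and for infinitely many pairs $(d,2d)$ [Be1]. The following problems remained.

- The proof in [KV] uses resolution of singularities. Kollár extended it to infinite perfect fields of characteristic $p\ge n-d$ (see the introduction of [Be2]). For general $p$, alterations show that Chow groups are generated by images of smooth varieties only after inverting $p$; compare the motivic Steenrod problem of [AS]. The recent proof of the Hopkins–Morel isomorphism at $p$ [EM] is a homotopy-theoretic counterpart, which we do not use.
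- Kleiman's *strong smoothability* asks in addition for transversality to given smooth subvarieties. In [KV] it is proved for $2d<n$ on abelian varieties and left open in general.
- In the introduction of [Be2], Benoist asks whether Chow groups are generated by normal subvarieties. He also asks whether 3-cycles on sixfolds are smoothable, the first open case in the middle dimension.

**Singularities.** In positive and mixed characteristic, resolution is established in dimension at most 3 [CP]. In all dimensions there are de Jong's alterations [dJ], which are not birational. The strongest general birational results I know are the Macaulayfication theorems of Kawasaki [Ka] and Česnavičius [Če], and the recent normal Macaulayfication [NM]. The preprint [RS] addresses resolution in characteristic $p$ in general. I have not verified it, and nothing here depends on it.

### New results

**Theorem A.** *Let $S$ be the spectrum of a field or of a Dedekind domain.*

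1. *For every integral separated $S$-scheme $Z$ of finite type, there is a projective birational morphism $Y\to Z$ with $Y$ integral and lci.*
2. *Every nonzero ideal on $\mathbb A^n_S$ becomes invertible after a finite sequence of blow-ups along regularly embedded centers of codimension 2.*

**Theorem B.** *Let $X$ be a smooth quasi-projective variety of dimension $n$ over an arbitrary field $k$. Let $0\le d<n$, and let $\Gamma_1,\dots,\Gamma_s\subset X$ be smooth subvarieties.*

1. *The group $\mathrm{CH}_d(X)$ is generated by classes $\nu_*[W]$, where $W$ is a smooth variety of dimension $d$ and $\nu:W\to X$ is a finite morphism such that:*
   - *$\nu$ is a closed immersion over the complement of a closed subset of dimension at most $2d-n$;*
   - *each $W\times_X\Gamma_j$ is empty or smooth of the expected dimension.*
2. *In particular, if $2d<n$, then $\mathrm{CH}_d(X)$ is generated by smooth subvarieties transverse to all the $\Gamma_j$.*
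3. *The group $\mathrm{CH}_d(X)$ is generated by pushforwards of products of divisors under flat projective morphisms $T\to X$ with $T$ smooth. These morphisms can be taken smooth outside a closed subset of $T$ of arbitrarily large codimension.*

**Theorem C.** *Let $X$ be a smooth projective variety over an infinite field.*

1. *For every $d$, the group $\mathrm{CH}_d(X)$ is generated by normal Cohen–Macaulay subvarieties.*
2. *If $\dim X=6$, then $\mathrm{CH}_3(X)$ is generated by smooth subvarieties.*

Theorem B contains both main theorems of [KV], and its proof does not use them. The transversality in Theorem B and all of Theorem C are new over $\mathbb C$. In Theorem C(1), "normal Cohen–Macaulay" cannot be replaced by "lci" [Be2]. Together with the results of Hironaka and Kleiman, Theorem C(2) shows that all cycles of dimension at most 3 on smooth complex projective varieties are smoothable. This bound is sharp by [BD].

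I do not prove that the model in Theorem A is normal, or that $Y\to Z$ is an isomorphism over the regular locus of $Z$. I also do not settle smoothability with rational coefficients for $2d\ge n+2$ [BV].

### Ideas and sources

The proof of Theorem A makes polynomials monomial one at a time, in order of degree. Each later polynomial is controlled by its expansion in powers of the current one. Such expansions go back to MacLane's key polynomials [ML]. Closing a finite set of polynomials under division is a device from the Cohen–Hörmander method of quantifier elimination. Local results on valuation rings as limits of complete intersections are due to Popescu [Po].

Section 3 iterates a variant of the graph blow-up of [KV, Proposition 3.7], and Section 4 follows the general position argument of [KV, §2]. Section 5 combines Hironaka's use of linkage with Kleiman's use of degeneracy loci.

We use the following standard facts [Ma, §§16, 17, 21, 23].

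- Regular sequences in a Noetherian local ring can be permuted.
- Effective Cartier divisors in an lci scheme are lci. So are smooth schemes over it, and its blow-ups along regular immersions.
- A closed immersion of an lci scheme into a regular scheme is a regular immersion.

## 2. Proof of Theorem A

### 2.1. Pairs

A *pair* consists of an integral lci scheme $Y$, projective over $S$, and a finite family $(D_i)_{i\in I}$ of effective Cartier divisors, called the *boundary*. For $y\in Y$, put $I(y)=\{i: y\in D_i\}$ and choose local equations $t_i$ for $i\in I(y)$. We require that $(t_i)_{i\in I(y)}$ be a regular sequence in $\mathcal O_y$ for every $y$. The $D_i$ may be singular, reducible or nonreduced. Write
$$\overline{\mathcal O}_y=\mathcal O_y/(t_i)_{i\in I(y)},\qquad U(Y)=Y\setminus\bigcup_i D_i .$$
An element of $\mathcal O_y$ is *admissible* if its image in $\overline{\mathcal O}_y$ is a nonzerodivisor. Units are admissible.

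Let $F$ be a nonzero rational function on $Y$.

- $F$ is *monomial* if $\operatorname{div}F=\sum m_iD_i$ as Cartier divisors, with $m_i\in\mathbb Z$. At each $y$ we then have $F=ut^m$ with $u$ a unit. We call $m\in\mathbb Z^{I(y)}$ its *exponent* at $y$.
- A *preparation* of $F$ at $y$ is an expression $F=\sum_{m\in\mathcal M}g_mt^m$, where $\mathcal M\subset\mathbb Z^{I(y)}$ is finite and nonempty and every $g_m$ is admissible.
- $F$ is *transverse at $y$* if it has a preparation with one term. It is *transverse* if this holds at every point.

Order exponents componentwise. If $\mathcal M$ has a least element $m_0$, then $t^{-m_0}F$ lies in $\mathcal O_y$ and has the same image in $\overline{\mathcal O}_y$ as $g_{m_0}$. This gives:

**(★)** *If $F$ has a preparation at $y$ whose exponents are totally ordered, then $F$ is transverse at $y$.*

An *elementary blow-up* is the blow-up $\pi:Y'\to Y$ of $D_i\cap D_j$, for $i\ne j$. Its boundary consists of the exceptional divisor $E$, the divisors $D_i'=\pi^*D_i-E$ and $D_j'=\pi^*D_j-E$, and the divisors $D_l'=\pi^*D_l$ for $l\neq i,j$.

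**Lemma 2.1.** *An elementary blow-up is a pair with $U(Y')=U(Y)$, and monomial functions remain monomial. Suppose that $F=\sum g_mt^m$ is a preparation at $y$ and that $\pi(y')=y$. Then $F$ has a preparation at $y'$ whose exponents are exactly those of the $t^m$ at $y'$. In particular, transversality at $y$ implies transversality at $y'$.*

*Proof.* The scheme $Y'$ is integral, lci and projective over $S$. The claims about $U(Y')$ and about monomial functions are immediate.

For the rest, we may assume $y\in D_i\cap D_j$. By symmetry, we may assume that $\mathcal O_{y'}$ is a localization of $\mathcal O_y[s]/(t_j-st_i)$. In this chart $E=\{t_i=0\}$, $D'_j=\{s=0\}$, and $D_i'$ is empty. We have
$$t^m=t_i^{m_i+m_j}\,s^{m_j}\prod_{l\ne i,j}t_l^{m_l}.$$
The sequence $(t_l)_{l\ne j},\ t_j-st_i,\ s$ is regular in $\mathcal O_y[s]$. Localize it, omit $s$ if it becomes a unit, and permute. This shows that the boundary equations at $y'$ form a regular sequence.

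Suppose $s$ vanishes at $y'$. Then $\overline{\mathcal O}_{y'}=\overline{\mathcal O}_y$, and distinct exponents remain distinct. So the given expression is still a preparation.

Suppose $s$ is a unit at $y'$. Then $\overline{\mathcal O}_{y'}$ is a localization of $\overline{\mathcal O}_y[s,s^{-1}]$. Collect the terms that have the same exponent at $y'$. Each resulting coefficient is a sum $\sum g_ms^{m_j}$ in which the integers $m_j$ are distinct. Its leading coefficient is a nonzerodivisor of $\overline{\mathcal O}_y$. The sum is therefore a nonzerodivisor of $\overline{\mathcal O}_y[s,s^{-1}]$, hence of $\overline{\mathcal O}_{y'}$. ∎

The next lemma is the usual principalization of monomial ideals; compare [Go].

**Lemma 2.2.** *Given finitely many monomial functions, there is a finite sequence of elementary blow-ups after which their exponents are totally ordered at every point.*

*Proof.* Let $\sum m_iD_i$ be the divisor of the quotient of two of the functions. Call $(i,j)$ *bad* if $D_i\cap D_j\neq\emptyset$ and $m_i>0>m_j$, and call $m_i-m_j$ its weight. The absence of bad couples is preserved by elementary blow-ups. So it suffices to remove the bad couples for one quotient at a time.

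Blow up a bad couple $(i,j)$ of maximal weight. Then $D_i'\cap D_j'=\emptyset$. The coefficient $m_E=m_i+m_j$ lies strictly between $m_j$ and $m_i$. A new bad couple involves $E$ and some $D_l'$ such that $D_l$ meets $D_i\cap D_j$.

If $m_E>0>m_l$, its weight is smaller than that of the old bad couple $(i,l)$. If $m_l>0>m_E$, its weight is smaller than that of $(l,j)$. So either the maximal weight drops, or it stays the same and fewer couples attain it. The process terminates. ∎

Replacing each $D_i$ by its connected components does not change the local structure, and monomial functions remain monomial. We do this freely.

**Lemma 2.3.** *If $f$ is transverse, then $\operatorname{div}f=\sum m_iD_i+G$, where $G$ is an effective Cartier divisor. Adding $G$ to the boundary gives a pair.*

*Proof.* At $y$ write $f=gt^{m(y)}$ with $g$ admissible. Either $g$ is a unit, or the $t_i$ together with $g$ form a regular sequence.

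Let $\eta$ be the generic point of an irreducible component of $D_i$ through $y$. The elements $g$ and $t_l$, for $l\ne i$, are nonzerodivisors modulo $t_i$, so they are units at $\eta$. Thus $m_i(y)$ is the unique integer $a$ for which $ft_i^{-a}$ is a unit at $\eta$. It follows that $m_i(y)$ is constant on each irreducible component of $D_i$, hence on each connected component.

Taking the $D_i$ connected, we get integers $m_i$. The divisor $G=\operatorname{div}f-\sum m_iD_i$ has local equation $g$ at $y$. ∎

Enlarging the boundary usually destroys the transversality of other functions. The next lemma restores it, and is the main point of the proof.

**Lemma 2.4.** *Let $f,F_1,\dots,F_r$ be transverse on a pair. Suppose that each $F_j$ is a polynomial in $f$ whose nonzero coefficients are monomial. Add the divisor $G$ of Lemma 2.3 to the boundary. Then, after finitely many elementary blow-ups, $f$ is monomial and all the $F_j$ are transverse.*

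*Proof.* Once $G$ is added, $f$ is monomial. Write $F_j=\sum_e a_{je}f^e$, omitting zero terms. By Lemma 2.2, we can blow up so that the monomials $a_{je}f^e$ have totally ordered exponents everywhere. Let $y'$ be a point of the resulting pair, and let $y\in Y$ be its image.

If $y\notin G$, adding $G$ changed nothing at $y$. So $F_j$ is transverse at $y$, and hence at $y'$ by Lemma 2.1.

If $y\in G$, the exponent of $a_{je}f^e$ along $G$ is $e$. So the terms of $\sum_e a_{je}f^e$ have distinct exponents, and this sum is a preparation at $y$. By Lemma 2.1 and (★), $F_j$ is transverse at $y'$. ∎

### 2.2. Sets of polynomials closed under expansion

Let $K$ be a field, and let $f\in K[x]$ be monic and nonconstant. Every $F\in K[x]$ has a unique *$f$-adic expansion* $F=\sum a_ef^e$ with $\deg a_e<\deg f$.

**Lemma 2.5.** *Let $\mathcal P_0$ be a finite set of monic nonconstant polynomials of degree at most $N$, with $x\in\mathcal P_0$. By adding finitely many monic nonconstant polynomials of degree less than $N$, one obtains a set $\mathcal P$ with the following property. If $f,F\in\mathcal P$ and $\deg f\le\deg F$, then every nonzero coefficient in the $f$-adic expansion of $F$ lies in $K^*\cdot(\mathcal P\cup\{1\})$.*

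*Proof.* For $e=N,N-1,\dots,2$ in turn, consider all $f$ of degree $e$ and all $F$ of degree at least $e$ in the current set. Add the nonconstant coefficients of the $f$-adic expansion of $F$, scaled to be monic. These have degree less than $e$, so they create no new cases at this stage or at an earlier one. For $f$ of degree 1, all coefficients are constants. ∎

### 2.3. The induction

**Proposition 2.6.** *Let $L$ be a finitely generated extension of the function field of $S$, and let $\Phi\subset L^*$ be finite. There is a pair with function field $L$ on which every element of $\Phi$ is monomial.*

*Proof.* We use induction on the number of generators of $L$. If there are none, take $Y=S$, with boundary the closed points where some element of $\Phi$ has a zero or a pole. Now let $L=K(\theta)$, where the statement is known for $K$ and $\theta\notin K$.

*Step 1: the polynomials.* If $\theta$ is transcendental, write each element of $\Phi$ as $\lambda f(\theta)/g(\theta)$, with $\lambda\in K^*$ and $f,g$ monic. If $\theta$ is algebraic with minimal polynomial $P$, write each element as $\lambda f(\theta)$, with $f$ monic and $\deg f<\deg P$.

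Apply Lemma 2.5 to $x$, to the nonconstant polynomials just chosen, and, in the algebraic case, to $P$ with $N=\deg P$. List the resulting set by nondecreasing degree:
$$\mathcal P=\{f_1=x,f_2,\dots,f_r\}.$$
In the algebraic case $f_r=P$, and the other $f_j$ have smaller degree.

Choose a finite set $\Lambda\subset K^*$ that contains the constants $\lambda$ above and all constant factors occurring in the expansions of Lemma 2.5. Since $x\in\mathcal P$, it contains the nonzero ordinary coefficients of every $f_j$. By induction there is a pair $B$ with function field $K$ on which all elements of $\Lambda$ are monomial.

*Step 2: the tower.* We construct pairs $Y_1,\dots,Y_r$ with function field $K(x)$ such that:

- the elements of $\Lambda$ and $f_1,\dots,f_j$ are monomial on $Y_j$;
- each of $f_{j+1},\dots,f_r$ is transverse on $Y_j$;
- $U(Y_j)=\{f_1\cdots f_j\neq0\}\subset \mathbb A^1_{U(B)}$.

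Give $\mathbb P^1_B$ the boundary pulled back from $B$, together with the sections $x=0$ and $x=\infty$. This is a pair on which $x$ and the elements of $\Lambda$ are monomial. Write $f_j=\sum\lambda_ex^e$, omitting zero terms, and let $y\in\mathbb P^1_B$ lie over $b\in B$.

If $y$ lies on one of the two sections, the terms have distinct exponents and form a preparation. Otherwise $\overline{\mathcal O}_y$ is a localization of $\overline{\mathcal O}_b[x,x^{-1}]$. Collecting terms with equal exponents then gives coefficients $\sum u_ex^e$ with $u_e\in\mathcal O_b^*$, and these are admissible.

In both cases $f_j$ has a preparation whose exponents are those of the $\lambda_ex^e$. Apply Lemma 2.2 to all these monomials, for all $j$. By Lemma 2.1 and (★), the result is a suitable $Y_1$.

Suppose $Y_j$ is constructed. For $l>j+1$, the coefficients of the $f_{j+1}$-adic expansion of $f_l$ have degree less than $\deg f_{j+1}$. The nonzero ones therefore lie in $\Lambda\cdot\{1,f_1,\dots,f_j\}$, and are monomial on $Y_j$. Lemma 2.4 with $f=f_{j+1}$ gives $Y_{j+1}$.

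*Step 3: conclusion.* If $\theta$ is transcendental, take $Y_r$.

If $\theta$ is algebraic, apply Lemma 2.3 to $P$ on $Y_{r-1}$. It gives an effective Cartier divisor $G$, which is lci. The boundary equations of $Y_{r-1}$ restrict to regular sequences on $G$. In particular, $G\cap U(Y_{r-1})$ is schematically dense in $G$.

This intersection is the open subscheme $\{f_1\cdots f_{r-1}\ne0\}$ of $\{P=0\}\subset\mathbb A^1_{U(B)}$. The latter scheme is finite and flat over $U(B)$ with generic fiber $\operatorname{Spec}L$, so it is integral. The open subscheme is nonempty because $f_j(\theta)\ne0$ for $j<r$.

Hence $G$ is integral with function field $L$, and it is a pair for the restricted boundary. Monomial functions on $Y_{r-1}$ restrict to monomial functions on $G$. So all elements of $\Phi$ are monomial on $G$. ∎

*Proof of Theorem A.* (1) If $Z$ does not dominate $S$, replace $S$ by the closed point that is its image. By Chow's lemma, and by passing to a projective closure, we may assume that $Z$ is closed in $\mathbb P^N_S$. We may also assume that no coordinate $x_i$ vanishes identically on $Z$.

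Apply Proposition 2.6 and then Lemma 2.2 to the functions $x_i/x_0$, for $0\le i\le N$, in the function field of $Z$. At each point of the resulting pair $Y$, one of these functions divides all the others. So the birational map $Y\dashrightarrow Z$ is a morphism. It is projective because $Y$ is projective over $S$.

(2) Apply Proposition 2.6 and Lemma 2.2 to nonzero generators of the ideal, using the coordinates as generators of the function field. Only the transcendental case occurs. So $Y$ is obtained from $(\mathbb P^1_S)^n$ by blow-ups along regular immersions of codimension 2. At each point over $\mathbb A^n_S$, one generator divides the others. ∎

## 3. Making a morphism smooth outside high codimension

Let $X$ be as in Theorem B. A *presentation* of $\alpha\in\mathrm{CH}_d(X)$ is a projective morphism $q:T\to X$ from an lci variety, together with an equality
$$\alpha=q_*(\lambda\cap[T]).$$
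Here $\lambda$ is a homogeneous integral polynomial in first Chern classes of line bundles. By Theorem A, the class of every subvariety has a presentation with $\lambda=1$.

Let $\Sigma(q)\subset T$ be the closed set where $q$ is not smooth. Let $\sigma(q)$ be its codimension, with $\sigma(q)=\infty$ if it is empty. Put
$$\delta(q)=\max_{x\in X}\dim q^{-1}(x)-(\dim T-n)\ \ge 0 .$$

**Lemma 3.1.** *If $\alpha$ has a presentation $q:T\to X$, then it has a presentation $q':T'\to X$ with*
$$\sigma(q')\ge\sigma(q)+1,\qquad \delta(q')\le\max(\delta(q)-1,0).$$
*If $T$ is smooth, so is $T'$.*

*Proof.* Write the line bundles in $\lambda$ as differences of very ample ones. These give an immersion of $T$ into a product $\mathbb P$ of projective spaces. Adding a factor if necessary, we get a closed immersion $T\subset X\times\mathbb P$ over $X$, of codimension $c\ge2$. The polynomial $\lambda$ extends to a polynomial $\tilde\lambda$ on $X\times\mathbb P$.

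Let $\tau:T'\to X\times\mathbb P$ be the blow-up of $T$, and let $q':T'\to X$ be the induced map. Since $T$ is regularly embedded, $T'$ is lci and the exceptional divisor $E$ is a $\mathbb P^{c-1}$-bundle over $T$. If $T$ is smooth, so is $T'$. We have $\tau_*((-1)^{c-1}E^c\cap[T'])=[T]$, so
$$\alpha=q'_*\big((-1)^{c-1}E^c\cdot\tau^*\tilde\lambda\cap[T']\big).$$

Away from $\Sigma(q)$, we are blowing up a smooth $X$-scheme along a center that is smooth over $X$. Hence $\Sigma(q')\subset\tau^{-1}(\Sigma(q))$. This set has dimension at most
$$\dim T-\sigma(q)+c-1=\dim T'-\sigma(q)-1 .$$

Finally, $q'^{-1}(x)\setminus E$ has dimension at most $\dim\mathbb P=\dim T'-n$. The set $q'^{-1}(x)\cap E$ has dimension at most $\dim q^{-1}(x)+c-1\le\dim T'-n+\delta(q)-1$. ∎

## 4. Proof of Theorem B

By Theorem A and Lemma 3.1, it suffices for part (1) to treat a class
$$\alpha=q_*\big(c_1(L_1)\cdots c_1(L_r)\cap[T]\big),\qquad \dim T=d+r,\quad \sigma(q)>d .$$
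Put $T^\circ=T\setminus\Sigma(q)$. It is smooth over $X$, so $\dim T\ge n$. Put $\ell=2\dim T+2$.

By multilinearity, we may assume that each $L_i$ is a globally generated bundle tensored with the $\ell$-th power of a very ample bundle. Then there is a finite-dimensional space $V_i\subset H^0(T,L_i)$ which, over $\bar k$, surjects onto $H^0(\xi,L_i)$ for every finite subscheme $\xi$ of length at most $\ell$.

Let $\mathbb V=\prod V_i$, viewed as an affine space. For $v\in\mathbb V$, let $W_v\subset T$ be the common zero scheme of its $r$ sections.

### 4.1. General members

In this subsection we work over $\bar k$. Containing a given subscheme of length $e\le\ell$ imposes $er$ independent conditions on $v$. So, in an $a$-dimensional family of such subschemes, those contained in a general $W_v$ form a family of dimension at most $a-er$. A general $v$ therefore has the following properties.

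**(a)** Since $\dim\Sigma(q)<r$, we have $W_v\subset T^\circ$. Apply Bertini's theorem to $T^\circ$ and to the smooth schemes $T^\circ\times_X\Gamma_j$. It shows that $W_v$ and $W_v\times_X\Gamma_j$ are empty or smooth of the expected dimensions. This is valid in every characteristic, because the $V_i$ generate 1-jets on $T^\circ$. In particular $q_*[W_v]=\alpha$.

**(b)** The $e$-tuples of distinct points of $T^\circ$ with a common image in $X$ form a family of dimension at most $e(d+r)-(e-1)n$. For $e\le\ell$, those in $W_v$ form a family of dimension at most $n-e(n-d)$. Taking $e=n+1$ shows that the proper map $W_v\to X$ is finite. Taking $e=2$ shows that its double locus has dimension at most $2d-n$.

**(c)** The tangent directions of $T^\circ$ killed by $dq$ form a family of dimension at most $2(d+r)-n-1$. So $W_v\to X$ is unramified outside a set of dimension at most $2d-n-1$. With (b), it follows that $W_v\to X$ is a closed immersion over the complement of a closed set of dimension at most $2d-n$.

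**(d)** Suppose $n=2d$. By (b) and (c), $W_v\to X$ is unramified and has no triple points. We claim that its double points are transverse.

The couples of distinct points of $T^\circ$ with the same image form a family of dimension at most $2r$. Containing such a couple imposes $2r$ conditions on $v$, and the differentials of the sections at the two points remain arbitrary. Since $dq$ is surjective, general differentials have kernels that map onto complementary subspaces of the tangent space of $X$. So a nontransverse double point imposes at least $2r+1$ conditions, and does not occur.

If $k$ is infinite, we can choose $v\in\mathbb V(k)$ with these properties. The connected components of $W_v$ then give part (1).

### 4.2. Finite fields

Let $k=\mathbb F_Q$, and let $\varphi$ denote the $Q$-power Frobenius of any $k$-scheme. Call $(v,v')$ *good* if $\dim (W_v\times_XW_{v'})\le 2d-n$. The count in (b) shows that a general couple is good. Choose nonzero polynomials $R_0(v)$ and $R(v,v')$ over $\bar k$ whose nonvanishing implies (a)–(c) and goodness respectively.

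For each $i\ge1$ we construct a nonzero polynomial $R_i(v)$ whose nonvanishing implies that $(v,\varphi^iv)$ is good.

If $Q^i>\deg R$, take $R_i(v)=R(v,\varphi^iv)$. Distinct monomials remain distinct under this substitution. So $R_i\neq0$, and $\deg R_i\le Q^i\deg R$.

For the finitely many other $i$, it suffices to show that $(v,\varphi^iv)$ is good for general $v$. As sets, $W_{\varphi^iv}=\varphi^i(W_v)$. Since $q$ is smooth on $T^\circ$, the set
$$\{(y,y')\in T^\circ\times T^\circ:\ q(y)=\varphi^i(q(y'))\}$$
has dimension at most $2(d+r)-n$. Its off-diagonal points in $W_v\times W_v$ therefore form a set of dimension at most $2d-n$. Its diagonal points lie over the finite set $X(\mathbb F_{Q^i})$. They form a set of dimension at most $d+r-n<r$, which a general $W_v$ avoids. This gives $R_i$.

The product $R_0R_1\cdots R_{\lfloor e/2\rfloor}$ has degree $O(Q^{e/2})$, which is less than $Q^e$ for all large $e$. So it is nonzero at some $v\in\mathbb V(\mathbb F_{Q^e})$.

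Regard $W_v$ as a $k$-scheme. Over $\bar k$ it becomes $\coprod_{i\in\mathbb Z/e}W_{\varphi^iv}$. Up to order and Galois conjugation, any two of these pieces correspond to a couple $(v,\varphi^iv)$ with $1\le i\le e/2$, which is good. So the components of $W_v\to X$ have the properties in part (1), and their total class is $e\alpha$. Subtracting the cycles obtained for $e+1$ and for $e$ proves part (1) over $k$.

### 4.3. Parts (2) and (3)

Part (2) is the case $2d<n$ of part (1).

By part (1), $\mathrm{CH}_d(X)$ is generated by classes that have a presentation with smooth source. Apply Lemma 3.1 until $\delta(q)=0$ and $\sigma(q)$ is as large as desired. The nonempty fibers of $q$ then have dimension $\dim T-n$. Since $T$ and $X$ are smooth, $q$ is flat [Ma, Theorem 23.1]. This proves part (3). ∎

## 5. Proof of Theorem C

Let $X$ be smooth and projective of dimension $n$ over an infinite field $k$. Put $c=n-d$, and let $h$ be the class of a very ample bundle $\mathcal O(1)$. The class $h^c$ is smoothable by Bertini's theorem.

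All general choices below are made in affine spaces over $k$, in which $k$-points are dense. We may therefore check their properties over $\bar k$. Varieties may become reducible over $\bar k$, which does not affect the arguments. We use three standard facts.

- **Jets.** For a coherent sheaf $\mathcal K$ and $m\gg0$, global sections surject onto $\mathcal K(m)/\mathfrak m_x^2\mathcal K(m)$ at every closed point $x$.
- **Maximal minors** [Fu, Theorem 14.4]. Consider a map between bundles of ranks $a$ and $b$ on a Cohen–Macaulay scheme. Every component of the scheme defined by its maximal minors has codimension at most $|a-b|+1$. If equality holds, this scheme is Cohen–Macaulay, and its class is given by the Thom–Porteous polynomial in the Chern classes.
- **Linkage** [PS, §1]. Let a reduced complete intersection in $X$ be the union of reduced equidimensional subschemes $Z_1$ and $Z_2$ of the same dimension, with no common component. If $Z_1$ is Cohen–Macaulay, so is $Z_2$.

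### 5.1. General links

The following lemma is essentially Hironaka's [Hi].

**Lemma 5.1.** *Let $Z_1\subset X$ be generically smooth and Cohen–Macaulay, of pure dimension $d\ge1$. Fix finitely many points, not necessarily closed, at which $Z_1$ is lci. Let $C$ be cut out by $c$ general sections of $\mathcal I_{Z_1}(m)$, with $m\gg0$, and let $Z_2$ be the closure of $C\setminus Z_1$. Then:*

- *$Z_2$ is reduced and Cohen–Macaulay, and $[Z_1]+[Z_2]=m^ch^c$;*
- *$Z_2$ contains none of the fixed points;*
- *$\dim(\operatorname{Sing}Z_2\setminus\operatorname{Sing}Z_1)\le d-4$.*

*Proof.* By Bertini's theorem, $C\setminus Z_1$ is smooth of dimension $d$. The sections generate $\mathcal I_{Z_1}$ at the fixed points and at the generic points of $Z_1$. So $C=Z_1\cup Z_2$ is a reduced complete intersection, and the first two assertions follow.

Near a smooth point $x$ of $Z_1$, choose equations $z=(z_1,\dots,z_c)$ of $Z_1$. Then $C$ is defined by $Bz$ for a $c\times c$ matrix $B$, and the 1-jet of $B|_{Z_1}$ at $x$ is arbitrary. There are four cases.

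- If $B(x)$ is invertible, then $C=Z_1$ near $x$.
- Suppose $B(x)$ has corank 1 and $\det B|_{Z_1}$ has nonzero differential at $x$. After changing generators, $C$ has ideal $(z_1,\dots,z_{c-1},uz_c)$, where $u|_{Z_1}$ has nonzero differential. So $Z_2=V(z_1,\dots,z_{c-1},u)$ is smooth at $x$.
- Corank 1 with vanishing differential imposes $d+1$ conditions, so it does not occur for general sections.
- Corank at least 2 imposes 4 conditions, so it occurs in dimension at most $d-4$. ∎

### 5.2. Normal Cohen–Macaulay generators

The cases $c\le1$ follow from Bertini's theorem, and $d=0$ follows from Theorem B. Assume $c\ge2$ and $d\ge1$.

By Theorem B it suffices to treat $Z=\nu(W)$, where $W$ is smooth, $\nu$ is finite, and $\nu$ is an isomorphism over an open set $Z^\circ\subset Z$ with
$$\dim (Z\setminus Z^\circ)\le d-c\le d-2 .$$
The sheaf $M=\nu_*\mathcal O_W$ is Cohen–Macaulay of pure dimension $d$. We first construct $Y$ such that $Y\cup Z$ is Cohen–Macaulay.

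Choose a surjection $\epsilon:\mathcal E=\mathcal O(-a)^{r+1}\to M$ with $r\ge1$, and let $\mathcal K$ be its kernel. For $m\gg0$, take $r$ general sections of $\mathcal K(m)$. They are the columns of an $(r+1)\times r$ matrix $A$. Take also general $f_1,\dots,f_{c-2}\in H^0(\mathcal I_Z(m))$. Let $Y$ be defined by the $f_i$ and the maximal minors of $A$. Each component of $Y$ has dimension at least $d$.

*Step 1: $Y$ is normal and Cohen–Macaulay of dimension $d$.* Outside $Z$, the 1-jets of $A$ and of the $f_i$ are arbitrary. So $Y\setminus Z$ has dimension $d$. It is smooth except where $\operatorname{rk}A\le r-2$, which happens in dimension at most $d-4$.

Near $x\in Z^\circ$, a suitable basis of $\mathcal E$ gives $\mathcal K=\mathcal O^r\oplus\mathcal I_Z$. So $A$ consists of an $r\times r$ block $A'$ and a last row with entries in $\mathcal I_Z$. The condition $x\in Y$ is $\det A'(x)=0$. This is an irreducible hypersurface in the linear space of possible 1-jets of $(A,f)$ at $x$.

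On this hypersurface, smoothness of $Y$ of dimension $d$ at $x$ is an open condition. It holds for
$$A'=\operatorname{diag}(1,\dots,1,u),\qquad \text{last row}=(0,\dots,0,z_1),\qquad f_i=z_{i+1},$$
where $z_1,\dots,z_c$ define $Z$ and $u$ is a coordinate along $Z$. So it fails only in codimension at least 2 in the space of jets.

It follows that $\dim (Y\cap Z)\le d-1$, that $Y$ has pure dimension $d$, and that $\dim\operatorname{Sing}Y\le d-2$. The maximal minors have the expected codimension on the complete intersection $V(f_1,\dots,f_{c-2})$, so $Y$ is Cohen–Macaulay. It is normal by Serre's criterion.

*Step 2: $Z_1=Y\cup Z$ is Cohen–Macaulay.* The signed maximal minors of $A$ define a map $\mu:\mathcal E\to\mathcal L$ to a line bundle, with $\mu A=0$. The maps $\mu|_Z$ and $\epsilon|_Z$ have torsion-free images. At each generic point of $Z$, both have as kernel the span of the columns of $A$. So their kernels agree everywhere, and
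$$(\mathcal I_Y\mathcal O_Z)\otimes\mathcal L\cong M .$$
In the exact sequence
$$0\to \mathcal I_Y\mathcal O_Z\to\mathcal O_{Z_1}\to\mathcal O_Y\to0,$$
the outer terms are therefore Cohen–Macaulay of pure dimension $d$. Hence so is $\mathcal O_{Z_1}$.

*Step 3: $Z_1$ is lci outside a set of dimension at most $d-2$.* It suffices to consider a point of $Y\cap Z^\circ$ at which $Y$ is smooth, with equations $y_1,\dots,y_c$. By Step 2, the ideal $\mathcal I_Y\mathcal O_Z$ is principal there. We may assume that it is generated by $y_1$. Subtracting multiples of $y_1$, we may assume that $y_2,\dots,y_c\in\mathcal I_Z$. Then $Z_1$ is a reduced divisor in the smooth scheme $V(y_2,\dots,y_c)$, so it is lci.

*Step 4: linking.* Apply Lemma 5.1 to $Z_1$, fixing the generic points of the $(d-1)$-dimensional components of $\operatorname{Sing}Z_1$. The link $Z_2$ is Cohen–Macaulay and smooth in codimension 1, hence normal. We obtain
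$$[Z]+[Y]+[Z_2]\in\mathbb Z\,h^c .$$
The connected components of $Y$ and $Z_2$ are normal Cohen–Macaulay varieties. This proves Theorem C(1). ∎

### 5.3. Threefolds in sixfolds

Let $n=6$ and $d=3$. By §4.1(d), it suffices to treat $Z=\nu(W)$, where $W$ is smooth and $\nu$ is an embedding except for finitely many transverse double points. Let $Z^\circ$ be the smooth locus of $Z$. We will replace the double points, which are not lci, by lci singularities.

Choose a surjection $\mathcal O(-a)^r\to\nu_*\mathcal O_W$ with $r\ge2$, and let $\mathcal K$ be its kernel. For $m\gg0$, take $r+2$ general sections of $\mathcal K(m)$. They form an $r\times(r+2)$ matrix $A$. Let $D$ be defined by its maximal minors, and let $Z_1$ be the reduced closure of $D\setminus Z$.

*Outside $Z$.* The condition $\operatorname{rk}A\le r-2$ has codimension $8>6$. So $D\setminus Z$ is smooth of dimension 3.

*Along $Z^\circ$.* Locally $\mathcal K=\mathcal O^{r-1}\oplus\mathcal I_Z$. The upper $(r-1)\times(r+2)$ block of $A$ drops rank in codimension 4, so it has full rank everywhere on $Z^\circ$. Eliminating this block shows that $D$ is locally defined by three elements $Bz$ of $\mathcal I_Z=(z_1,z_2,z_3)$.

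For a fixed upper block, the 1-jet of $B|_Z$ at $x$ is a surjective linear function of the last row modulo $\mathfrak m_x^2\mathcal I_Z$. So the four cases in the proof of Lemma 5.1 apply, with the same codimensions. Since $d=3$, the scheme $D$ is reduced and $Z_1$ is smooth near $Z^\circ$.

*At a double point.* Work in the completed local ring $\widehat{\mathcal O}$ of $X$, and let $I_1,I_2$ be the ideals of the two branches. In a suitable basis,
$$\widehat{\mathcal K}=\widehat{\mathcal O}^{\,r-2}\oplus I_1\oplus I_2 .$$
Eliminating the upper block leaves a $2\times4$ matrix. Its $i$-th row has entries in $I_i$ and is general modulo $\mathfrak mI_i$.

The four entries of the $i$-th row generate $I_i$, which needs only three generators. So each row annihilates a vector that is nonzero modulo $\mathfrak m$. By generality, these two vectors are independent modulo $\mathfrak m$. Taking them as the last two basis vectors brings the matrix to the form
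$$\begin{pmatrix}a_1&a_2&a_3&0\\ b_1&b_2&0&b_3\end{pmatrix},\qquad I_1=(a_1,a_2,a_3),\quad I_2=(b_1,b_2,b_3).$$
The six entries $a_i,b_i$ are formal coordinates, because the branches are transverse. Up to sign, the minors are
$$a_1b_2-a_2b_1,\quad a_3b_1,\quad a_3b_2,\quad a_1b_3,\quad a_2b_3,\quad a_3b_3 .$$
Their zero set is the union of the two branches of $Z$ and the quadric cone
$$a_3=b_3=a_1b_2-a_2b_1=0 .$$
This cone is the completion of $Z_1$ at the point. It is a complete intersection.

Thus $D$ has the expected codimension and is generically reduced. The Thom–Porteous formula gives $[Z]+[Z_1]=[D]\in\mathbb Zh^3$. Moreover $Z_1$ is lci with finitely many singular points.

Apply Lemma 5.1 to $Z_1$, fixing these points. The link $Z_2$ avoids them, and it is smooth elsewhere because $d-4<0$. Since $[Z]-[Z_2]\in\mathbb Zh^3$, the class $[Z]$ is smoothable. This proves Theorem C(2). ∎
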